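# Higher Euler inequalities for the crossing number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph with $n$ vertices and $m$ edges satisfies
$$\operatorname{cr}(G)\ge\binom{d-1}{2}\Big(m-dn+\binom{d+1}{2}\Big)\qquad(3\le d\le n),$$
with analogues for bipartite graphs and for orientable surfaces. The case $d=3$ is Euler's bound, and equality is attained for every $d$. Optimizing $d$ gives the crossing lemma with leading constant $2/27$. This is more than twice the previous best constant and is within a factor $1.22$ of optimal. For bipartite graphs with arbitrary part sizes, we determine the least crossing number in the midrange within a factor $9/8$.

## 1. Introduction

Graphs are finite and simple, with $n$ vertices and $m$ edges. A bipartite graph has parts $X,Y$ of sizes $x,y$. We write $\operatorname{cr}_g$ for the crossing number on the closed orientable surface of genus $g$, and $\operatorname{cr}=\operatorname{cr}_0$.

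### Previous results

Huang, Ouyang and Dong [12] proved that a bipartite 1-planar graph with $2\le x\le y$ has $m\le 2n+4x-12$, and asked for an analogue for 2-planar graphs. (A graph is *$k$-planar* if it has a plane drawing with at most $k$ crossings on each edge.) Their question is an instance of a basic problem: how many crossings do $m$ edges force?

The crossing lemma [3, 15] gives $\operatorname{cr}(G)\ge c\,m^3/n^2$ for $m\ge4n$. Pach, Spencer and Tóth [20] showed that for $n\ll m\ll n^2$ the least crossing number is $(\kappa+o(1))m^3/n^2$, where $\kappa$ is the *midrange crossing constant*.

Lower bounds on $\kappa$ have come from analysing $k$-planar graphs for small $k$ and then sampling vertices; see for example [21, 1, 6]. The best is $\kappa\ge648/17689\approx1/27.3$, due to Büngener, Franz, Kaufmann and Pfister [6]. For bipartite graphs the best constant is $1024/16875$, due to Büngener and Pfister [7]. The best upper bound is $\kappa<8/(9\pi^2)$, due to Lepsveridze and Solé-Pi [16], who improved a construction of Pach and Tóth.

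For complete and complete bipartite graphs, OpenAI [18, 19] recently announced proofs of the Harary–Hill and Zarankiewicz conjectures. Balko [5] gives an exposition of the first, which states that
$$\operatorname{cr}(K_n)=H(n):=\tfrac14\lfloor\tfrac n2\rfloor\lfloor\tfrac{n-1}2\rfloor\lfloor\tfrac{n-2}2\rfloor\lfloor\tfrac{n-3}2\rfloor .$$

### New results

**Theorem 1.** *For every graph $G$ and all integers $g\ge0$ and $3\le d\le n$,*
$$\operatorname{cr}_g(G)\ \ge\ \binom{d-1}{2}\left(m-dn+(1-g)\binom{d+1}{2}\right).$$

**Theorem 2.** *For every bipartite graph $G$ and all integers $g\ge 0$, $2\le a\le x$ and $2\le b\le y$,*
$$\operatorname{cr}_g(G)\ \ge\ (a-1)(b-1)\big(m-ay-bx+(1-g)ab\big).$$

The cases $d=3$ and $a=b=2$ are the classical consequences of Euler's formula. In the plane, for $K_n$ and $K_{x,y}$, the right-hand sides become $\binom{d-1}2\binom{n-d}2$ and $(a-1)(x-a)(b-1)(y-b)$. Their maxima are exactly the Hill and Zarankiewicz numbers. The main consequence of the theorems concerns the densities between these extremes.

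**Theorem 3 (crossing lemma).**

1. *If $m\ge3n$, then*
$$\operatorname{cr}(G)\ge\operatorname{cr}_1(G)\ge\frac{m(m-3n)(2m-3n)}{27n^2}.$$
*In particular, $\kappa\ge2/27$.*
2. *If $G$ is bipartite and $m\ge2n$, then*
$$\operatorname{cr}(G)\ge\operatorname{cr}_1(G)\ge\frac{(m-2n)^3}{27xy}.$$
3. *If $x+y\ll m\ll xy$, there are bipartite graphs with these parameters and $\operatorname{cr}(G)\le(1+o(1))\,m^3/(24xy)$.*

Part 1 improves on [6] for all $m\ge8n$. The midrange coefficients of $m^3/n^2$ compare as follows.

| | Previous lower bound | New lower bound | Upper bound |
|---|---|---|---|
| All graphs | $0.0366$ | $2/27\approx0.0741$ | $0.0901$ [16] |
| Bipartite graphs | $0.0607$ | $4/27\approx0.1481$ | $1/6\approx0.1667$ (part 3) |

Section 5 gives applications to $k$-planar graphs, incidences, exact crossing numbers and list colouring.

### Method and credit

The outline of the proof follows OpenAI's proof for $K_n$ [18], as presented in [5]. That proof uses signed intersection numbers, which go back to Tutte [24]. It evaluates a space of polynomials at the crossing pairs, and it proves that this evaluation is injective by repeated division. Its cycles and test polynomials come from Lagrange interpolation and require all edges to be present.

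Three new ingredients make the argument work for an arbitrary graph.

* We use polynomials whose coefficients lie in a space of stresses, and show that this class is closed under the required division (Lemma 8).
* We attach independent indeterminates to the vertices, and isolate one vertex by differentiating with respect to its indeterminate (Lemma 7).
* We show that the resulting quadratic form at that vertex has no nontrivial zero (Lemma 5).

Related stress spaces occur in rigidity theory [8, 13]. The use of generic parameters, derivations and anisotropy is inspired by Adiprasito [2] and by Papadakis and Petrotou [22].

## 2. Two lemmas

### The intersection form

Fix a drawing of $G=(V,E)$ with $\operatorname{cr}_g(G)$ crossings on an oriented surface $\Sigma$ of genus $g$. As usual, we may assume that the edges are piecewise smooth simple arcs, that crossings are transversal, and that adjacent edges do not cross.

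Orient the edges. Put $\varepsilon_v(e)=1$ if $v$ is the tail of $e$, and $\varepsilon_v(e)=-1$ if $v$ is its head. At each vertex, list the incident edges in counterclockwise order, starting anywhere. Define $J:E\times E\to\mathbb Q$ as follows.

* If $e,f$ have no common endpoint, $J(e,f)$ is their signed number of crossings.
* If $e_j\ne e_l$ are the $j$th and $l$th edges at $v$, then $J(e_j,e_l)=\frac12\varepsilon_v(e_j)\varepsilon_v(e_l)\operatorname{sgn}(l-j)$.
* $J(e,e)=0$.

A *cycle* is a vector $\varphi=(\varphi_e)_{e\in E}$ with $\sum_{e\ni v}\varepsilon_v(e)\varphi_e=0$ for every vertex $v$.

**Lemma 4.** *The space of rational cycles has a subspace $Z_0$ of codimension at most $g$ such that*
$$\sum_{e,f}J(e,f)\varphi_e\psi_f=0\qquad\text{for all }\varphi,\psi\in Z_0.\tag{1}$$

*Proof.* We show that, for any cycles $\varphi,\psi$, the sum is the intersection number of their classes in $H_1(\Sigma;\mathbb Q)$.

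Replace the vertices by small discs. Outside the discs, replace each edge $e$ by a strand of weight $\varphi_e$ just to its right and a strand of weight $\psi_e$ just to its left. The intersections between $\varphi$-strands and $\psi$-strands give the terms of (1) for edges with no common endpoint.

On the boundary of the disc at $v$, choose points $o,o'$, in this counterclockwise order, in the gap before the first edge. Join $o$ by chords to the ends of the $\varphi$-strands, and join $o'$ to the ends of the $\psi$-strands. This closes up both cycles. The outward weights of these chords are $\varphi_j=\varepsilon_v(e_j)\varphi_{e_j}$ and $\psi_l=\varepsilon_v(e_l)\psi_{e_l}$.

The $j$th $\varphi$-chord crosses the $l$th $\psi$-chord exactly when its end comes first, and the crossing is then positive. Since $\sum_{j,l}\varphi_j\psi_l=0$, the contribution of the disc equals $\frac12\sum_{j,l}\pm\varphi_j\psi_l$, with the plus sign when the $\varphi$-end comes first. The terms with $j\ne l$ are those in (1). The terms with $j=l$ cancel between the two ends of each edge, because the order of the two strands is reversed there. This proves the claim.

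The $2g$-dimensional space $H_1(\Sigma;\mathbb Q)$ has a $g$-dimensional subspace on which the intersection form vanishes. Let $Z_0$ be its preimage. ∎

### An anisotropic quadratic form

**Lemma 5.** *Let $u_1,\dots,u_D$ be elements of a field $K$. Let $p_1,\dots,p_D\in K[z]$ be polynomials of degree less than $k$, not all zero, such that*
$$\sum_j u_j^{\,i}\,p_j(z)=0\qquad(0\le i<k).\tag{2}$$
*Put*
$$\Phi=\sum_{j<l}(u_l-u_j)\,p_j(u_l)\,p_l(u_j).$$

1. *If $K=\mathbb R$ and $u_1<\dots<u_D$, then $\Phi<0$.*
2. *If $K=\mathbb Q(t_1,\dots,t_n)$ and the $u_j$ are distinct members of the set of indeterminates, in any order, then $\Phi\ne0$.*

*Proof.* For part 1, write
$$p_j(z)=\sum_{i<k}p_{ji}z^i=\sum_{\alpha<k}c_{j\alpha}(z-u_j)^\alpha .$$
Then $c_{j\alpha}=\sum_{i\ge\alpha}\binom i\alpha p_{ji}u_j^{\,i-\alpha}$. The expression $u_j^{\,i-\alpha}(u-u_j)^\alpha$ has degree $i<k$ in $u_j$. Hence (2) gives $\sum_jc_{j\alpha}(u-u_j)^\alpha=0$ for all $u$.

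For $u\notin\{u_1,\dots,u_D\}$ we can therefore define
$$F_\alpha(u)=\sum_{u_j<u}c_{j\alpha}\frac{(u-u_j)^\alpha}{\alpha!}=-\sum_{u_l>u}c_{l\alpha}\frac{(u-u_l)^\alpha}{\alpha!}.$$
These functions are piecewise polynomial and vanish outside $[u_1,u_D]$. Use the first expression for $F_\alpha$ and the second for $F_\beta$. The beta integral gives
$$\int_{\mathbb R} F_\alpha F_\beta\,du=-\sum_{j<l}c_{j\alpha}c_{l\beta}(-1)^\beta\frac{(u_l-u_j)^{\alpha+\beta+1}}{(\alpha+\beta+1)!}.$$
Multiplying by $(\alpha+\beta+1)!$ and summing, we obtain
$$-\Phi=\sum_{\alpha,\beta<k}(\alpha+\beta+1)!\int_{\mathbb R}F_\alpha F_\beta\,du=\int_{\mathbb R}\int_0^\infty\Big(\sum_{\alpha<k} F_\alpha(u)s^\alpha\Big)^2s\,e^{-s}\,ds\,du .$$
Let $j$ be least with $p_j\ne0$. Then some $F_\alpha$ is nonzero on an interval immediately to the right of $u_j$, so the last integral is positive.

For part 2, embed $K$ in $\mathbb R$ by sending the indeterminates to algebraically independent real numbers with $u_1<\dots<u_D$. Then apply part 1. ∎

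We will apply part 2 at every vertex, each time with an embedding suited to the order of the edges at that vertex.

## 3. Proof of Theorems 1 and 2

We treat the general case (G) and the bipartite case (B) together. In case (B), orient every edge from $X$ to $Y$.

Let $K=\mathbb Q(t_v:v\in V)$, where the $t_v$ are independent indeterminates. All dimensions below are over $K$. Let $Z\subseteq K^E$ be the $K$-span of $Z_0$. Identity (1) holds on $Z$. Since $Z$ has a rational basis, it is closed under each derivation $\partial/\partial t_v$, applied coordinatewise.

### 3.1. Polynomials and stresses

For $h\in K[\xi,\eta]$ and an edge $e$ with tail $u$ and head $v$, write $h(e)=h(t_u,t_v)$. Define spaces $A\subset W\subset K[\xi,\eta]$ and polynomials $R_e$ as follows.

**(G)** The spaces $W$ and $A$ consist of the symmetric polynomials of degree at most $d-1$ and at most $d-3$, respectively, in each variable. Thus $\dim W=\binom{d+1}2$ and $\dim A=\binom{d-1}2$. Put
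$$R_e=(\xi-t_u)(\xi-t_v)(\eta-t_u)(\eta-t_v).$$
For every vertex $w$, put $d_w=d$ and $k_w=d-2$.

**(B)** The spaces $W$ and $A$ consist of the polynomials of bidegree at most $(a-1,b-1)$ and at most $(a-2,b-2)$, respectively. Thus $\dim W=ab$ and $\dim A=(a-1)(b-1)$. Put
$$R_e=(\xi-t_u)(\eta-t_v).$$
Put $d_w=b$ for $w\in X$ and $d_w=a$ for $w\in Y$, and let $k_w=d_w-1$.

In both cases, $R(e,f):=R_f(e)=R_e(f)$ is zero exactly when $e$ and $f$ have a common endpoint. Expanding the product, we can write
$$R_f=\sum_i r'_i(f)\,r_i,\qquad R(e,f)=\sum_i r_i(e)\,r'_i(f).\tag{3}$$
Here $r_i,r'_i\in\mathbb Q[\xi,\eta]$ do not depend on the edges. They can be taken symmetric of degree at most 2 in each variable in case (G), and of bidegree at most $(1,1)$ in case (B). Therefore $r_iA\subseteq W$ and $r'_iA\subseteq W$.

For a vertex $v$, put $h|_v(z)=h(t_v,z)$, except that $h|_v(z)=h(z,t_v)$ when $v\in Y$ in case (B). If $e$ joins $v$ and $w$, then $h(e)=h|_v(t_w)$, provided that $h$ is symmetric in case (G). The map $h\mapsto h|_v$ sends $W$ onto the polynomials of degree less than $d_v$. It sends $A$ into the polynomials of degree less than $k_v$.

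Define the space of *stresses*
$$S=\{\omega\in K^E:\ (h(e)\,\omega_e)_{e\in E}\in Z\text{ for all }h\in W\}.$$
The vectors $(h(e)\omega_e)_e$, for $h\in W$, are all cycles if and only if
$$\sum_{e=vw}\varepsilon_v(e)\,q(t_w)\,\omega_e=0\qquad\text{for all }v\in V\text{ and all }q\in K[z]\text{ with }\deg q<d_v.\tag{4}$$
The sum runs over the edges at $v$.

**Lemma 6.** $\dim S\ge m-\sum_vd_v+(1-g)\dim W$.

*Proof.* The system (4) amounts to $\sum_vd_v$ linear equations. For $h\in W$, take $q=h|_v$ at each vertex $v$ and add the resulting equations. Every edge occurs twice with opposite signs, so the sum is identically zero.

The map $h\mapsto(h|_v)_{v\in V}$ is injective on $W$, because $n\ge d$ in case (G) and $x\ge a$ in case (B). So (4) has rank at most $\sum_vd_v-\dim W$. Requiring the cycles to lie in $Z$ adds at most $g$ equations for each element of a basis of $W$. ∎

Call a family $P=(P_e)_{e\in E}$ of polynomials in $K[\xi,\eta]$ *balanced* if, for every monomial, the vector of its coefficients in the $P_e$ belongs to $S$. Let $U$ be the space of balanced families with all $P_e\in A$. Then $U\cong A\otimes S$.

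We have $\sum_vd_v=dn$ in case (G) and $\sum_v d_v=bx+ay$ in case (B). By Lemma 6, both theorems will follow from
$$\dim U\le\operatorname{cr}_g(G).\tag{5}$$

Fix a basis of $A$ consisting of rational polynomials, and let $\mu,\nu$ range over it. For $P,Q\in U$, write $P_e=\sum_\mu\omega^\mu_e\,\mu$ and $Q_e=\sum_\nu\theta^\nu_e\,\nu$, with $\omega^\mu,\theta^\nu\in S$. By (3),
$$P_e(f)\,Q_f(e)\,R(e,f)=\sum_{\mu,\nu,i}\big[\omega_e^\mu\,\nu(e)\,r_i(e)\big]\,\big[\theta_f^\nu\,\mu(f)\,r'_i(f)\big].\tag{6}$$
Each bracket, viewed as a vector indexed by $E$, lies in $Z$ by the definition of $S$.

### 3.2. Evaluation at crossings is injective

Let $\Omega$ be the set of ordered pairs $(e,f)$ of edges with no common endpoint and with $J(e,f)\ne0$. This set is symmetric, and $|\Omega|\le2\operatorname{cr}_g(G)$. Put
$$N=\{P\in U:\ P_e(f)=0\text{ for all }(e,f)\in\Omega\}.$$
We will show that $N=0$.

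**Lemma 7.** *If $P\in N$, then $R_e$ divides $P_e$ for every edge $e$.*

*Proof.* Fix a vertex $v$, and let $\partial=\partial/\partial t_v$. In (6), take $Q=P$ and differentiate the first bracket only:
$$C(e,f):=\sum_{\mu,\nu,i}\partial\big[\omega_e^\mu\,\nu(e)\,r_i(e)\big]\cdot\big[\omega_f^\nu\,\mu(f)\,r'_i(f)\big].$$
Since $Z$ is closed under $\partial$, identity (1) gives
$$\sum_{e,f}J(e,f)\,C(e,f)=0.\tag{7}$$
Put $\dot R(e,f)=\sum_i\partial(r_i(e))\,r'_i(f)$. By the product rule,
$$\begin{aligned}C(e,f)={}&\Big(\sum_\mu(\partial\omega^\mu_e)\,\mu(f)\Big)P_f(e)\,R(e,f)+P_e(f)\Big(\sum_\nu\omega^\nu_f\,\partial(\nu(e))\Big)R(e,f)\\&+P_e(f)\,P_f(e)\,\dot R(e,f).\end{aligned}$$
If $(e,f)\in\Omega$, then $P_e(f)=P_f(e)=0$, so $C(e,f)=0$. Hence only pairs of distinct adjacent edges contribute to (7). For these pairs $R(e,f)=0$, so only the last term of $C(e,f)$ remains.

If $v\notin e$, then $\dot R(e,f)=0$. If $e$ joins $v$ and $w$, then by (3), $\dot R(e,f)$ is the derivative of the polynomial $R_f|_w(z)$ at $z=t_v$. That polynomial is zero when $w\in f$. Thus only pairs of edges that meet at $v$ contribute to (7).

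Let $e_1,\dots,e_D$ be the edges at $v$, in the order used to define $J$. Let $w_j$ be the other end of $e_j$, and put $u_j=t_{w_j}$. Then
$$R_{e_l}|_{w_j}(z)=\begin{cases}(z-t_v)(z-u_l)(u_j-t_v)(u_j-u_l)&\text{in case (G)},\\ (z-t_v)(u_j-u_l)&\text{in case (B)}.\end{cases}$$
Put $\gamma_j=u_j-t_v$ in case (G), and $\gamma_j=1$ in case (B). Differentiating gives
$$\dot R(e_j,e_l)=\pm\gamma_j\gamma_l\,(u_l-u_j),$$
with the plus sign in case (G) and the minus sign in case (B). Define
$$p_j=\varepsilon_v(e_j)\,\gamma_j\,P_{e_j}|_v\in K[z].$$
Since $P_{e_j}(e_l)=P_{e_j}|_v(u_l)$, equation (7) becomes
$$\sum_{j<l}(u_l-u_j)\,p_j(u_l)\,p_l(u_j)=0.$$

The $p_j$ have degree less than $k_v$. They also satisfy (2) with $k=k_v$. To see this, apply (4) to each $\omega^\mu$, with $q(z)=(z-t_v)z^i$ in case (G) and $q(z)=z^i$ in case (B). By Lemma 5, all the $p_j$ are zero.

So $P_e|_v=0$ whenever $v$ is an endpoint of $e$. It follows that each linear factor of $R_e$ divides $P_e$; in case (G) this uses the symmetry of $P_e$. These factors are pairwise coprime, so $R_e$ divides $P_e$. ∎

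**Lemma 8.** *If $P\in U$ and $R_e$ divides $P_e$ for every $e$, then $(P_e/R_e)_{e\in E}\in U$.*

*Proof.* The quotients lie in $A$, so we need only show that they form a balanced family. Let $\rho_e(\xi)$ be the product of the factors of $R_e$ that involve $\xi$. We prove the following claim.

> Suppose that $(\rho_eT_e)_e$ is balanced, and that every $T_e$ has $\xi$-degree less than $d$ in case (G), or less than $a$ in case (B). Then $(T_e)_e$ is balanced.

The lemma follows by applying the claim and then its counterpart for $\eta$, in which $b$ replaces $a$.

Let $\varphi\mapsto\sum_e\lambda_e\varphi_e$ be any linear functional that vanishes on $Z$. The hypothesis gives
$$\sum_e\lambda_e\,h(e)\,\rho_e(\xi)\,T_e=0\qquad(h\in W).\tag{8}$$
We must prove the same identity without the factor $\rho_e$. In the sums below, $u$ and $v$ denote the tail and head of $e$.

*Case (B).* For $0\le i\le a$ and $0\le j<b$, put $M_{ij}=\sum_e\lambda_e\,t_u^it_v^j\,T_e$. The expression $(t_u^i-\xi^i)t_v^j$ equals $\rho_e(\xi)$ times a fixed $K[\xi]$-linear combination of values $h(e)$ with $h\in W$. So (8) gives $M_{ij}=\xi^iM_{0j}$.

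Since $M_{aj}$ has $\xi$-degree less than $a$, taking $i=a$ gives $M_{0j}=0$. Hence all $M_{ij}$ vanish.

*Case (G).* For $0\le i,j\le d$, put $M_{ij}=M_{ji}=\sum_e\lambda_e\,(t_u^it_v^j+t_u^jt_v^i)\,T_e$. The expression
$$(t_u^i-\xi^i)(t_v^j-\xi^j)+(t_u^j-\xi^j)(t_v^i-\xi^i)$$
equals $\rho_e(\xi)$ times a fixed symmetric polynomial in $t_u,t_v$, of degree at most $d-1$ in each, with coefficients in $\mathbb Q[\xi]$. So (8) gives
$$M_{ij}-\xi^jM_{i0}-\xi^iM_{0j}+\xi^{i+j}M_{00}=0.\tag{9}$$

Every $M_{ij}$ has $\xi$-degree less than $d$. Taking $i=j=d$ in (9) gives $M_{dd}-2\xi^dM_{d0}+\xi^{2d}M_{00}=0$, so $M_{00}=M_{d0}=0$. Taking $i=d$ then gives $M_{dj}=\xi^dM_{0j}$, so $M_{0j}=0$ for all $j$. By (9), all $M_{ij}$ vanish.

In both cases $\sum_e\lambda_eh(e)T_e=0$ for all $h\in W$, as required. ∎

Suppose that $N\ne0$. Choose a nonzero $P\in N$ for which $\max_e\deg P_e$ is least. By Lemmas 7 and 8, the family $(P_e/R_e)_e$ lies in $U$. It lies in $N$, because $R_e(f)\ne0$ for $(e,f)\in\Omega$. It is nonzero and has smaller maximum degree, a contradiction.

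Thus $N=0$, and the map
$$\operatorname{ev}:U\to K^\Omega,\qquad \operatorname{ev}(P)(e,f)=P_e(f),$$
is injective.

### 3.3. The image has at most half the dimension

Define a bilinear form on $K^\Omega$ by
$$\langle p,q\rangle=\sum_{(e,f)\in\Omega}J(e,f)\,R(e,f)\,p(e,f)\,q(f,e).$$
Its matrix has exactly one nonzero entry in each row and each column, so the form is nondegenerate. The product $J(e,f)R(e,f)$ vanishes outside $\Omega$. Hence (6) and (1) give
$$\langle\operatorname{ev}P,\operatorname{ev}Q\rangle=\sum_{e,f}J(e,f)\,P_e(f)\,Q_f(e)\,R(e,f)=0\qquad(P,Q\in U).$$
The image of $\operatorname{ev}$ is therefore contained in its own orthogonal complement. Consequently
$$2\dim U\le|\Omega|\le2\operatorname{cr}_g(G).$$
This proves (5), and with it Theorems 1 and 2. ∎

**Remark.** The proof applies to any drawing in which adjacent edges do not cross. In such a drawing it bounds the number of *pairs* of edges with a nonzero signed number of crossings.

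## 4. Proof of Theorem 3

A plane drawing is also a drawing on the torus, so $\operatorname{cr}(G)\ge\operatorname{cr}_1(G)$.

**Part 1.** Put $s=m/n\ge3$. Choose an integer $d\ge3$ with $\frac32(d-1)\le s\le\frac32d$. Then $d\le s<n$, so Theorem 1 gives
$$\operatorname{cr}_1(G)/n\ge\ell(s):=\binom{d-1}2(s-d).$$
The function $f(s)=s(s-3)(2s-3)/27$ is convex for $s\ge3/2$. It agrees with the linear function $\ell$ at both ends of the interval $[\frac32(d-1),\frac32d]$. The common values are $(d-1)(d-2)(d-3)/4$ and $d(d-1)(d-2)/4$. Hence $\ell(s)\ge f(s)$, which is the claim.

**Part 2.** We may assume that $\Delta=m-2n$ is positive. Take
$$a=1+\Big\lceil\frac{\Delta}{3y}\Big\rceil,\qquad b=1+\Big\lceil\frac{\Delta}{3x}\Big\rceil .$$
Then $ay+bx\le\frac23\Delta+2n$, so $m-ay-bx\ge\Delta/3>0$. Since $m\le xy$, this also gives $a<x$ and $b<y$. By Theorem 2,
$$\operatorname{cr}_1(G)\ge\frac\Delta{3y}\cdot\frac\Delta{3x}\cdot\frac\Delta3 .$$

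**Part 3.** We use a layered drawing, a planar counterpart of the toroidal drawings of Guy and Jenkyns [11]. Fix $0<\delta<1$ and put $L=\lfloor2(1-\delta)xy/m\rfloor$. Then $L$, $x/L$ and $y/L$ all tend to infinity.

On the flat cylinder $(\mathbb R/\mathbb Z)\times\mathbb R$, take $2L$ horizontal circles. On them place, alternately, $\lfloor x/L\rfloor$ vertices of $X$ and $\lfloor y/L\rfloor$ vertices of $Y$, independently and uniformly at random. Leave the remaining vertices isolated. Join every two vertices on consecutive circles by a shortest segment. The number of edges is $(2-o(1))xy/L$, which is eventually at least $m$.

Almost surely, adjacent edges do not cross. Two nonadjacent edges in the same strip have independent horizontal displacements $\phi,\psi$, each uniform in $[-\frac12,\frac12]$. Their relative starting position is uniform and independent of $\phi,\psi$. Their expected number of crossings is therefore $\mathbb E|\phi-\psi|=1/3$. So some placement has at most
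$$2L\cdot\frac16\Big(\frac{xy}{L^2}\Big)^2=\frac{1+o(1)}{(1-\delta)^3}\cdot\frac{m^3}{24xy}$$
crossings. The cylinder embeds in the plane. Delete the surplus edges, and let $\delta$ tend to zero slowly. ∎

## 5. Applications

### Density of $k$-planar graphs

For large $k$, the crossing lemmas of [6] and [7] give about $3.69\sqrt k\,n$ edges for general $k$-planar graphs and $2.87\sqrt k\,n$ for bipartite ones. The next result lowers the leading coefficients to $2.60$ and $1.84$. It also takes the part sizes into account.

**Corollary 9.** *Let $G$ be $k$-planar, with $k\ge1$. Then*
$$m\le\tfrac14\big(9+\sqrt{9+108k}\big)\,n.$$
*If $G$ is bipartite and $x\ge2$, then also*
$$m\le3n+\sqrt{27kxy/2}\qquad\text{and}\qquad m\le2y+(6k+2)(x-2).$$

*Proof.* We have $\operatorname{cr}(G)\le km/2$. If $s=m/n\ge3$, Theorem 3 gives $(s-3)(2s-3)\le27k/2$. This yields the first bound.

If $G$ is bipartite and $m\ge3n$, the AM–GM inequality and Theorem 3 give
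$$m(m-3n)^2\le(m-2n)^3\le27xy\cdot km/2.$$
This yields the second bound.

For the third bound, delete all vertices of $Y$ of degree at most 2. This does not decrease $\Delta:=m-2y$, and afterwards $m\le3\Delta$. Put $b=3k+1$. If $y<b$, then $\Delta\le(x-2)y\le b(x-2)$. Otherwise, Theorem 2 with $a=2$ gives
$$3k\big(\Delta-b(x-2)\big)\le km/2\le3k\Delta/2.$$
In either case $\Delta\le2b(x-2)$. ∎

For $k=2$ the last bound reads $m\le2n+12x-28$. This is an inequality of the form requested in [12, Problem 4]. We do not claim that its coefficient of $x$ is optimal.

### Incidences

**Corollary 10.** *The number $I$ of incidences between $p$ points and $\ell$ lines in the plane satisfies*
$$I\le(27/4)^{1/3}(p\ell)^{2/3}+3p+\ell .$$

Here $(27/4)^{1/3}<1.89$. The corresponding constant is $2.44$ in [1], and [6] gives about $2.39$.

*Proof.* Following Székely [23], join consecutive points along each line. The resulting graph has $m\ge I-\ell$ edges and crossing number at most $\ell^2/2$. If $m<3p$, we are done. Otherwise Theorem 3 gives $\frac2{27}(m-3p)^3/p^2\le\ell^2/2$. ∎

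### Exact values

Erdős and Guy [10] asked for the least crossing number of a graph with given numbers of vertices and edges. The next result determines it in a range near the complete graph. It also shows that Theorem 1 is attained in the plane for every $d$.

**Corollary 11.** *Let $d\ge3$ and $0\le s\le d$. The least crossing number of a graph with $2d$ vertices and $\binom{2d}2-s$ edges is*
$$H(2d)-s\binom{d-1}2.$$
*It is attained by $K_{2d}$ minus a matching of size $s$.*

The value for $K_{2d}$ minus a matching was conjectured by Mohar [17], whose antipodal drawings we use. The cases $s=0,1,d$ of that conjecture appear in [18, 5].

*Proof.* Theorem 1 gives the lower bound $\binom{d-1}2\big(\binom d2-s\big)$, which is the stated number.

For the upper bound, take $d$ lines from one ruling of the hyperboloid $z_1^2+z_2^2-z_3^2=1$, and project them radially to the unit sphere. Each ray from the origin meets the hyperboloid at most once, and the lines have distinct directions, all on the asymptotic cone. So the closures of their images are pairwise disjoint half great circles. Rotate each slightly to obtain general position. Take their $2d$ endpoints as vertices, and join all non-antipodal pairs by shortest arcs.

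These arcs make up $\binom d2$ great circles, one for every two antipodal pairs. Two such circles cross twice if they share no vertex, and otherwise meet only at vertices. This gives $6\binom d4$ crossings.

Now add $d-s$ of the half circles as edges. Each crosses exactly the $\binom{d-1}2$ great circles that avoid its endpoints, once each. The total is
$$6\binom d4+(d-s)\binom{d-1}2=\binom{d-1}2\Big(\binom d2-s\Big).\qquad∎$$

### A list version of Albertson's conjecture

Albertson's conjecture states that $\chi(G)\ge r$ implies $\operatorname{cr}(G)\ge\operatorname{cr}(K_r)$. A proof was recently given in [25]. Theorem 1 yields a stronger statement for $r\ge11$. Together with the cases $r\le12$ from [4], this also gives a short proof of the conjecture.

**Corollary 12.** *Let $r\ge11$. If $G$ has list chromatic number at least $r$, then $\operatorname{cr}(G)\ge\operatorname{cr}(K_r)$. The inequality is strict unless $G$ contains $K_r$.*

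*Proof.* We may assume that $G$ contains no $K_r$. Fix lists of size $r-1$ from which $G$ cannot be coloured, and replace $G$ by a minimal subgraph that cannot be coloured from them. Its minimum degree is at least $r-1$, so $n\ge r+1$.

The list version of Dirac's theorem [9], due to Kostochka and Stiebitz [14], states that such a critical $K_r$-free graph satisfies
$$2m\ge(r-1)n+r-3.$$

If $r=2s+1$, then $s\ge5$ and $m-sn\ge s-1$. Theorem 1 with $d=s$ gives
$$\operatorname{cr}(G)\ge\binom{s-1}2\Big(s-1+\binom{s+1}2\Big)=H(r)+\tfrac12(s-1)(s^2-4s+2).$$
If $r=2s$, then $s\ge6$ and $m-(s-1)n\ge2s-1$. Theorem 1 with $d=s-1$ gives
$$\operatorname{cr}(G)\ge\binom{s-2}2\Big(2s-1+\binom s2\Big)=H(r)+\tfrac12(s-2)(s^2-6s+3).$$
In both cases $\operatorname{cr}(G)>H(r)$. Hill's classical drawings show that $H(r)\ge\operatorname{cr}(K_r)$. ∎

## 6. What remains open

We have not determined the midrange crossing constant. It now satisfies $2/27\le\kappa<8/(9\pi^2)$. For bipartite graphs, the optimal midrange coefficient of $m^3/(xy)$ lies between $1/27$ and $1/24$, and we conjecture that it is $1/24$.

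The same gap appears on the torus. As $x,y\to\infty$, Theorem 3 gives $\operatorname{cr}_1(K_{x,y})\ge(\frac1{27}-o(1))x^2y^2$. The lower and upper bounds of Guy and Jenkyns [11] have coefficients $1/60$ and $1/24$.
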